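\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Maass cusp forms as limits]{Maass cusp forms as limits of Laplace eigenfunctions of closed hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If closed hyperbolic surfaces are pinched to a surface $Y$ with cusps, then their rescaled Laplace eigenfunctions accumulate on combinations of square-integrable eigenfunctions and Eisenstein series of $Y$. This has been known since the work of Hejhal, Wolpert and Ji.

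We treat the converse problem inside the continuous spectrum. We prove that every eigenspace of Maass cusp forms of $Y$ has an orthonormal basis of $L^2$-limits of eigenfunctions of closed surfaces. Convergence holds along every pinching ray, away from finitely many geometric progressions that are determined by the scattering matrix of $Y$. Examples in every genus show that these exceptions do occur. We also determine which Eisenstein series are limits when one geodesic is pinched: for all but a discrete set of eigenvalues there are exactly two, up to scalars.
\end{abstract}
\maketitle

\section{Introduction}

Let $Y$ be an oriented hyperbolic surface of finite area, not necessarily connected, with $2k\geq2$ cusps that are grouped into $k$ pairs. Such a surface is a boundary point of a moduli space of closed hyperbolic surfaces. The closed surfaces $X$ near $Y$ have $k$ short geodesics, one for each pair of cusps. The Laplacian $\Delta_X$ has discrete spectrum. The Laplacian $\Delta_Y$ has the continuous spectrum $[\frac14,\infty)$, which is described by Eisenstein series, and it may have eigenvalues embedded in this interval. Their eigenfunctions are Maass cusp forms. How these two kinds of objects arise from eigenfunctions of closed surfaces is a basic problem in the theory of spectral degeneration.

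Below $\frac14$ the matter is settled. Colbois and Courtois \cite{CC} and Hejhal \cite{Hejhal} proved that the eigenvalues of $X$ in this range converge to those of $Y$. Above $\frac14$ the eigenvalues of $X$ become dense. By Ji and Zworski \cite{JZ} their number in a fixed interval is of order $\log(1/\ell)$, where $\ell$ is the length of the shortest geodesic. Every point of $[\frac14,\infty)$ is therefore a limit of eigenvalues, and it is the eigenfunctions that have to be studied.

Wolpert \cite{Wolpert} and Ji \cite{Ji1} showed that suitably rescaled eigenfunctions with bounded eigenvalues have nonzero subsequential limits, and that these are built from $L^2$-eigenfunctions and Eisenstein series of $Y$. In the opposite direction, Ji \cite{Ji2} approximated the embedded eigenfunctions of $Y$ by eigenfunctions of pseudo-Laplacians of $X$. These operators are obtained by deleting the constant Fourier mode along the collars, which is the mode responsible for the accumulation of eigenvalues. Later work concerns the limits of analytic eigenvalue branches \cite{Judge2}, and the convergence of the resolvent and of approximate Eisenstein series off the continuous spectrum \cite{Schulze}. As far as we know, the following questions have remained open.
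\begin{enumerate}[(i)]
\item Is a Maass cusp form with an embedded eigenvalue a limit of eigenfunctions of the Laplacian itself on closed surfaces?
\item If so, along which degenerating families?
\item Which Eisenstein series are limits?
\end{enumerate}

The difficulty is the following. A cusp form is an approximate eigenfunction on $X$. However, it may be spread over several true eigenfunctions, each of which has much of its mass in the collars. Indeed, Phillips and Sarnak \cite{PS1,PS2} found that arbitrarily small deformations can dissolve a cusp form into the continuous spectrum.

In this article we answer the first question affirmatively, and we give answers to the other two. We identify $L^2(X)$ with $L^2(Y)$ by an area-preserving map (Section~\ref{sec:pinch}). Let $\cC$ be an eigenspace of $\Delta_Y$ in $L^2(Y)$. We say that $\cC$ is \emph{attained} along a family $X\to Y$ if there are subspaces spanned by eigenfunctions of $\Delta_X$ whose orthogonal projections converge in norm to the projection onto $\cC$. Then, along a subsequence, orthonormal eigenfunctions of $\Delta_X$ converge to an orthonormal basis of $\cC$, both in $L^2$ and smoothly on compact sets.

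A \emph{pinching ray} is a family $(X_r)_{r>0}$ in which the short geodesics have lengths $r\omega_1,\dots,r\omega_k$ with fixed $\omega_j>0$, the twists about them are arbitrary, and the other Fenchel--Nielsen coordinates are smooth in $r\geq0$ and equal to those of $Y$ at $r=0$.

\begin{thmA}
Let $\lambda=\frac14+t_0^2$, $t_0\geq0$, be an eigenvalue of $\Delta_Y$ with eigenspace $\cC$, and let $(X_r)$ be a pinching ray.
\begin{enumerate}[{\rm (i)}]
\item If $t_0=0$, then $\cC$ is attained as $r\to0$.
\item If $t_0>0$, then $\cC$ is attained as $r\to0$ outside a set of finite measure with respect to $dr/r$. This set consists of short intervals around the points of at most $2k$ geometric progressions of ratio $e^{-\pi/t_0}$.
\end{enumerate}
In particular, $\cC$ has an orthonormal basis of $L^2$-limits of eigenfunctions of closed hyperbolic surfaces. If $\lambda$ is simple, then every cusp form in $\cC$ is such a limit.
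\end{thmA}

No assumption on multiplicities or arithmeticity is made. The progressions are given explicitly by the scattering matrix of $Y$. Theorem~A follows from estimates that apply to arbitrary closed surfaces near $Y$, see Theorem~\ref{thm:suff} and Proposition~\ref{prop:quarter}. These also show that $\cC$ is attained outside a set of Weil--Petersson density zero at $Y$ (Corollary~\ref{cor:WP}).

Our second result shows that the exceptional set in Theorem~A cannot be omitted. It involves the integrals from the dissolving criterion of Phillips and Sarnak, which we recall in \eqref{W}.

\begin{thmB}
Let $\lambda>\frac14$. If the Phillips--Sarnak integrals in the direction of a pinching ray do not all vanish on $\cC$, then there is a sequence $r_n\to0$ along no subsequence of which $\cC$ is attained.

This hypothesis holds, in every genus $g\geq2$, if all curves of a pants decomposition are given the length $r$ and $\lambda$ is the eigenvalue of any even Maass cusp form for $\PSL_2(\Z)$.
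\end{thmB}

For general sequences we obtain a sufficient condition which, under a nonvanishing hypothesis of the same kind, is also necessary (Corollary~\ref{cor:crit}). It shows that the critical distance in the remaining moduli is $(\log(1/\ell))^{-1/2}$.

For Eisenstein series the answer is of the opposite nature.

\begin{thmC}
Let $k=1$. For all $\lambda$ outside a discrete subset of $(\frac14,\infty)$, exactly two lines in the two-dimensional space of Eisenstein series with eigenvalue $\lambda$ consist of locally uniform limits of eigenfunctions of closed surfaces converging to $Y$. There are no other nonzero limits with this eigenvalue.
\end{thmC}

Theorem~\ref{thm:eis} gives a version for all $k$.

Several of our tools have a history. The truncation of constant terms is due to Lax and Phillips \cite{LP} and Colin de Verdi\`ere \cite{CdV}. The confinement of the other Fourier modes in a collar is used as in \cite{Wolpert,Ji1,Ji2}. For manifolds with long product necks, quantization conditions in terms of scattering matrices were established by M\"uller \cite{Mueller} and Grieser \cite{Grieser}, who also locates eigenvalues exponentially close to the embedded ones. In that setting the pieces joined by the necks stay fixed. Opening a hyperbolic cusp changes the metric everywhere, and this is the source of Theorem~B. The example in Theorem~B rests on the nonvanishing of an $L$-function in its region of absolute convergence, an idea that Judge \cite{Judge1} used for cone deformations.

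Section~\ref{sec:prelims} contains the background on pinching and on scattering in a collar. The theorems are proved in Section~\ref{sec:proof}, and Section~\ref{sec:remarks} discusses their scope. The Appendix contains the construction of the family of metrics that we use.

\section{Preliminaries}\label{sec:prelims}

\subsection{Pinching}\label{sec:pinch}

The cusps of $Y$ have disjoint neighborhoods $\{y\geq1\}$ with metric $y^{-2}(dx^2+dy^2)$, $x\in\R/\Z$. We call them the \emph{ends}, call their complement the \emph{core}, and use the coordinate $\rho=1/y\in(0,1]$.

Fix a pants decomposition of $Y$, and let $\tau$ be the Fenchel--Nielsen coordinates, translated so that $\tau=0$ at $Y$. For $\ell=(\ell_1,\dots,\ell_k)$ let $Y_{\tau,\ell}$ be the surface with coordinates $\tau$ in which both cusps of the $j$-th pair are replaced by boundary geodesics of length $\ell_j$. Gluing these geodesics in pairs, with twists $\theta\in(\R/\Z)^k$, gives a closed surface $X=X(\tau,\ell,\theta)$. We set
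\[
 p=(\tau,\ell_1^2,\dots,\ell_k^2),\qquad \eps=|p|,\qquad L_j=\log\frac1{\ell_j},\qquad L=\max_jL_j .
\]
We write $X\to Y$ if $\eps\to0$. A sequence $X_n\to Y$ is \emph{balanced} if $\min_jL_j/L$ is bounded away from $0$. This is automatic for $k=1$ and on pinching rays. On a pinching ray we have $p=r^q\xi+O(r^{q+1})$ with $q\in\{1,2\}$ and $\xi\neq0$. We call $\xi$ the \emph{direction} of the ray.

\begin{lemma}\label{lem:family}
For small $\eps$ there are metrics $g_p$ on the manifold $Y$, smooth in $p$ up to $\ell_j=0$, with the following properties. The metric $g_0$ is that of $Y$, and $(Y,g_p)$ is isometric to the interior of $Y_{\tau,\ell}$. The area form of $g_p$ does not depend on $p$. On both ends of the $j$-th pair,
\begin{equation}\label{collar}
 g_p=\frac{d\rho^2}{\rho^2+\ell_j^2}+(\rho^2+\ell_j^2)\,dx^2 .
\end{equation}
\end{lemma}

Families of this kind are standard, see for instance \cite{Schulze}. A proof is given in the Appendix. From now on $L^2(X)=L^2(Y)$, and all integrals refer to the common area form. In $X$ the two ends of the $j$-th pair form a \emph{collar}. Giving $\rho$ a sign, we write it as $[-1,1]\times\R/\Z$. There the area form is $d\rho\,dx$ and
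\begin{equation}\label{lap}
 \Delta_X=-\partial_\rho(\rho^2+\ell_j^2)\partial_\rho-(\rho^2+\ell_j^2)^{-1}\partial_x^2 .
\end{equation}

\subsection{Cusp forms and Eisenstein series}\label{sec:forms}

For a function $v$ on $Y$ and a cusp $\alpha$, let $v_\alpha(\rho)=\int_0^1v(\rho,x)\,dx$ be the constant term in the corresponding end. We record its Cauchy data in the vectors
\[
 D(v)=\big(v_\alpha(1)\big)_\alpha,\qquad N(v)=\big(v_\alpha'(1)+\tfrac12v_\alpha(1)\big)_\alpha
\]
of $\C^{2k}$. Let $Kv$ equal $v$ on the core and $v-v_\alpha$ on the end $\alpha$. On $L^2(Y)$ this is an orthogonal projection, whose range we denote by $\cK$.

We use the following classical facts \cite{Iwaniec}. The Eisenstein series $E_\alpha(\cdot,s)$ are eigenfunctions of $\Delta_Y$ with eigenvalue $s(1-s)$. They are meromorphic in $s$ and regular on the line $\Rea s=\frac12$, and they are orthogonal to all cusp forms. The constant term of $E_\alpha(\cdot,s)$ at $\beta$ is
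\[
 \delta_{\alpha\beta}\,\rho^{-s}+\Phi_{\alpha\beta}(s)\,\rho^{s-1}.
\]
The scattering matrix $\Phi(s)$ is symmetric, unitary for $\Rea s=\frac12$, and real for real $s$. For $\Rea s>1$ its entries are $\Gamma(s-\frac12)/\Gamma(s)$ times absolutely convergent Dirichlet series.

For $\lambda\geq\frac14$ the space $\cC=\ker(\Delta_Y-\lambda)\subseteq L^2(Y)$ has finite dimension $m\geq0$ and consists of cusp forms. Thus $\cC\subseteq\cK$. Cusp forms and the nonconstant parts of Eisenstein series decay exponentially in $y$ with all derivatives, locally uniformly in $s$. Hence they vanish to infinite order at $\rho=0$.

In particular, every $u\in\cC$ is a smooth function on $X$. By \eqref{lap} the function $\Delta_Xu$ lies in $\cK$. It does not depend on $\theta$, and it is a smooth $L^2$-valued function of $p$. Thus
\begin{equation}\label{taylor}
 (\Delta_X-\lambda)u=\dot\Delta_pu+O(\eps^2\|u\|),
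\end{equation}
where $\dot\Delta_p$ is linear in $p$. The \emph{Phillips--Sarnak integrals} in the direction $p$ are the components of the linear map
\begin{equation}\label{W}
 W_p\colon\cC\to\C^{2k},\qquad W_pu=\Big(\int_Y\dot\Delta_pu\cdot E_\alpha(\cdot,\tfrac12+it_0)\Big)_\alpha ,
\end{equation}
where $\lambda=\frac14+t_0^2$.

Let $\Pi$ be the orthogonal projection onto $\cC$. With respect to $L^2(X)=\cC\oplus\cC^\perp$ we write
\begin{equation}\label{block}
 \Delta_X=\begin{pmatrix}A&G^*\\ G&H\end{pmatrix}.
\end{equation}
The operator $H$ is self-adjoint on $H^2(X)\cap\cC^\perp$ and has compact resolvent. The range of $G$ lies in $\cK\cap\cC^\perp$, and \eqref{taylor} gives
\begin{equation}\label{blockest}
 \|A-\lambda\|\ll\eps,\qquad \|G\|\ll\eps,\qquad \|G^*v\|\ll\eps\|Kv\|.
\end{equation}

\subsection{Scattering in a collar}

In a collar around a geodesic of length $l$, the constant term of an eigenfunction with eigenvalue $z$ solves
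\begin{equation}\label{ode}
 -\big((\rho^2+l^2)\phi'\big)'=z\phi .
\end{equation}
Let $z=s(1-s)$ with $s=\frac12+it$, where $t$ ranges over a compact subset of $(0,\infty)$. The solutions of \eqref{ode} extend to $\R$, and $\infty$ is a regular singular point. Hence there are vectors $a=(a_+,a_-)$ and $b=(b_+,b_-)$, the \emph{amplitudes} of $\phi$, such that
\begin{equation}\label{jost}
 \phi(\rho)=a_\pm|\rho|^{-s}\big(1+O(l^2\rho^{-2})\big)+b_\pm|\rho|^{s-1}\big(1+O(l^2\rho^{-2})\big)
\end{equation}
for $\pm\rho\geq2l$. The brackets are convergent power series in $l^2\rho^{-2}$, so \eqref{jost} may be differentiated.

Let $S(t)$ be the unitary $2\times2$ matrix that multiplies $(1,1)$ and $(1,-1)$ by
\[
 c_{\rm ev}=\frac{\Gamma(\frac12-s)\Gamma(\frac s2)^2}{\Gamma(s-\frac12)\Gamma(\frac{1-s}2)^2}
 \qquad\text{and}\qquad
 c_{\rm odd}=\frac{\Gamma(\frac12-s)\Gamma(\frac{1+s}2)^2}{\Gamma(s-\frac12)\Gamma(1-\frac s2)^2},
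\]
respectively.

\begin{lemma}\label{lem:collar}
A pair $(a,b)$ is the pair of amplitudes of a solution $\phi$ of \eqref{ode} if and only if $a=l^{2it}S(t)b$. In this case
\[
 \int_{-1}^1|\phi|^2\,d\rho=\big(2\log(1/l)+O(1)\big)|b|^2 .
\]
\end{lemma}

\begin{proof}
With $\sigma=\rho/l$, an even and an odd solution are
\[
 {}_2F_1\big(\tfrac s2,\tfrac{1-s}2;\tfrac12;-\sigma^2\big)\qquad\text{and}\qquad
 \sigma\,{}_2F_1\big(\tfrac{1+s}2,1-\tfrac s2;\tfrac32;-\sigma^2\big).
\]
By the connection formula for ${}_2F_1$, their leading terms as $\sigma\to\infty$ are constant multiples of
\[
 \frac{\Gamma(\frac12-s)}{\Gamma(\frac{1-s}2)^2}\sigma^{-s}+\frac{\Gamma(s-\frac12)}{\Gamma(\frac s2)^2}\sigma^{s-1}
 \quad\text{and}\quad
 \frac{\Gamma(\frac12-s)}{\Gamma(1-\frac s2)^2}\sigma^{-s}+\frac{\Gamma(s-\frac12)}{\Gamma(\frac{1+s}2)^2}\sigma^{s-1}.
\]
This proves the first assertion. It also shows that $\phi=O(l^{-1/2}|b|)$ on $[-2l,2l]$. On the rest of $[-1,1]$ we insert \eqref{jost}. The integrals of $|\rho|^{-1\pm2it}$ and of the error terms are bounded, and $|a|=|b|$. This gives the second assertion.
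\end{proof}

We order the cusps by pairs and define the unitary $2k\times2k$ matrix
\begin{equation}\label{U}
 U(z,\ell)=\Phi(\tfrac12+it)\bigoplus_{j=1}^k\ell_j^{2it}S(t),\qquad z=\tfrac14+t^2 .
\end{equation}
It describes a wave that is scattered once by the collars and once by the core. Let
\[
 \kappa(z,\ell)=\min_{|b|=1}\big|(I-U(z,\ell))b\big|
\]
be the distance from $1$ to its spectrum. For $z,z'$ in a compact subset of $(\frac14,\infty)$,
\begin{equation}\label{lip}
 |\kappa(z,\ell)-\kappa(z',\ell)|\leq\|U(z,\ell)-U(z',\ell)\|\ll L|z-z'| .
\end{equation}

\subsection{Notation}

The surface $Y$, the family $g_p$ and the number $\lambda=\frac14+t_0^2\geq\frac14$ are fixed, and $\eps$ is always sufficiently small. The constants implied by $O$, $\ll$ and $\asymp$ may depend on these fixed data, and on the ray or sequence under discussion. They never depend on the individual surface $X$. Along sequences we mostly suppress the index.

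\section{Proof of Theorems A, B and C}\label{sec:proof}

\subsection{Statement of the main estimates}

We first describe the mechanism informally. Nothing in this paragraph is used later. On $X$ a cusp form fails to be an eigenfunction by an error of size $\eps$. This error sends a wave of amplitude about $\eps$ into the collars. Summing over its repeated returns multiplies the amplitude by $(I-U)^{-1}$. By Lemma~\ref{lem:collar}, a wave of amplitude $1$ has norm about $\sqrt L$. One therefore expects the cusp form to be close to an eigenfunction when $\eps\sqrt L/\kappa$ is small.

Let $\lambda>\frac14$ and $m\geq1$. Let $\mu_1,\dots,\mu_m$ be the eigenvalues of the operator $A$ in \eqref{block}, and put
\[
 \kappa_X=\min_i\kappa(\mu_i,\ell),\qquad \delta_X=\frac{\eps\sqrt L}{\kappa_X}\in(0,\infty].
\]
By \eqref{blockest} and \eqref{lip},
\begin{equation}\label{kappa0}
 \kappa_X=\kappa(\lambda,\ell)+O(\eps L).
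\end{equation}

\begin{thm}\label{thm:suff}
If $\delta_X$ is sufficiently small, then $\Delta_X$ has a spectral projection $P$ of rank $m$ with $\|P-\Pi\|\ll\delta_X$. The corresponding eigenvalues are $\lambda+O(\eps)$.
\end{thm}

\begin{thm}\label{thm:nec}
Suppose that $\cC$ is attained along a balanced sequence $X_n\to Y$. Let $u_n\in\cC$ and $e_n\in\C^{2k}$ be unit vectors, and let $\nu_n\in\R$, such that
\[
 \|Au_n-\nu_nu_n\|=o\big(\eps L^{-1/2}\big)\qquad\text{and}\qquad|\langle W_pu_n,e_n\rangle|\gg\eps .
\]
Then $\eps\sqrt L=o\big(|(I-U(\nu_n,\ell))e_n|\big)$.
\end{thm}

Both theorems rest on an analysis of the equation
\begin{equation}\label{eq}
 (H-z)v=f,\qquad v\in H^2(X)\cap\cC^\perp,\quad f\in\cK\cap\cC^\perp ,
\end{equation}
for real $z$ near $\lambda$. In Section~\ref{sec:apriori} we show that $Kv$ is controlled by $f$ and finitely many Cauchy data. In Section~\ref{sec:match} we derive a linear system for these data. In these two sections $\lambda=\frac14$ and $m=0$ are allowed unless stated otherwise.

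\subsection{An a priori estimate}\label{sec:apriori}

If \eqref{eq} holds, then
\begin{equation}\label{eq2}
 (\Delta_X-z)v=f+G^*v\in\cK .
\end{equation}
Hence the constant term of $v$ solves the homogeneous equation \eqref{ode} on each collar.

\begin{lemma}\label{lem:apriori}
There is $c_0>0$ such that for $\eps\leq c_0$ and $|z-\lambda|\leq c_0$, all solutions of \eqref{eq} satisfy
\[
 \|Kv\|\ll|D(v)|+|N(v)|+\|f\| .
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of solutions with $\eps\to0$, $z\to\lambda$ and $\|Kv\|=1$, for which $D(v)$, $N(v)$ and $f$ tend to $0$. We pair \eqref{eq2} with $Kv$ and integrate by parts on the core and on the collars. The boundary terms of the nonconstant modes cancel, and we obtain
\[
 \int_{\text{core}}|\nabla v|^2+\int_{\text{collars}}|\nabla Kv|^2=z+\langle f,v\rangle+O\big(|D(v)|^2+|N(v)|^2\big)\ll1 .
\]
On the $j$-th collar $Kv$ has mean zero in $x$, so that
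\[
 \int|\nabla Kv|^2\geq4\pi^2\int\frac{|Kv|^2}{\rho^2+\ell_j^2}.
\]
Thus the integral of $|Kv|^2$ over $\{|\rho|\leq\eta\}$ is $O(\eta^2+\eps)$ for each $\eta>0$. By Rellich's theorem on the core and on the sets $\{\eta\leq|\rho|\leq1\}$, a subsequence of the functions $Kv$ converges in $L^2(Y)$. The limit $v_\infty$ has norm $1$ and is orthogonal to $\cC$.

The constant terms of $v$ solve \eqref{ode} with Cauchy data tending to $0$. So they tend to $0$ locally uniformly on $0<|\rho|\leq1$, and $v\to v_\infty$ in $L^2_{\rm loc}(Y)$. By \eqref{eq2} and \eqref{blockest} we get $(\Delta_Y-\lambda)v_\infty=0$. Hence $v_\infty\in\cC$, a contradiction.
\end{proof}

From now on $|z-\lambda|\leq c_0$. If $\lambda>\frac14$ we take $c_0<\lambda-\frac14$.

\subsection{The matching identity}\label{sec:match}

We write $a\cdot b=\sum_\alpha a_\alpha b_\alpha$.

\begin{lemma}\label{lem:green}
Let $F$ be one of the functions $E_\alpha(\cdot,\frac12+it)$ with $t$ in a fixed compact subset of $\R$, or one of the functions $\partial_sE_\alpha(\cdot,\frac12)$. Let $z'$ be its eigenvalue. Then all solutions of \eqref{eq} satisfy
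\begin{multline*}
 D(F)\cdot N(v)-N(F)\cdot D(v)\\
 =\int_Yf\,KF+O\Big(\big(\eps+|z-z'|\big)\big(|D(v)|+|N(v)|+\|f\|\big)\Big).
\end{multline*}
\end{lemma}

\begin{proof}
Note that $\partial_sE_\alpha(\cdot,\frac12)$ is an eigenfunction, since $s(1-s)$ is stationary at $s=\frac12$. We apply Green's formula for $g_p$ to $v$ and $F$ on the core, and to $Kv$ and $KF$ on the ends. There is no contribution from $\rho=0$, because $KF$ vanishes there to infinite order. At $\rho=1$ only the constant terms remain. With $\ell_\alpha$ denoting the length attached to the cusp $\alpha$, the result is
\[
 \int_Y(f+G^*v)\,KF-\int_YKv\cdot K(\Delta_X-z)F=\sum_\alpha(1+\ell_\alpha^2)\big(F_\alpha v_\alpha'-F_\alpha'v_\alpha\big)(1).
\]
By Lemma~\ref{lem:family} and \eqref{lap} we have $\|K(\Delta_X-z)F\|\ll\eps+|z-z'|$. Moreover $\ell_\alpha^2\leq\eps$. The claim now follows from \eqref{blockest} and Lemma~\ref{lem:apriori}.
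\end{proof}

Let $\lambda>\frac14$. For a solution $v$ of \eqref{eq}, let $a,b\in\C^{2k}$ collect the amplitudes of its constant terms in the $k$ collars.

\begin{prop}\label{prop:match}
Let $\lambda>\frac14$ and $z=\frac14+t^2$ with $t>0$. All solutions of \eqref{eq} satisfy
\begin{gather}
 \|Kv\|\ll|b|+\|f\|,\qquad \min_jL_j\,|b|^2\ll\|v-Kv\|^2\ll L\,|b|^2,\label{norms}\\
 (I-U(z,\ell))b=\frac1{2it}\Big(\int_Yf\,KE_\alpha(\cdot,\tfrac12+it)\Big)_\alpha+O\big(\eps(|b|+\|f\|)\big).\label{match}
\end{gather}
\end{prop}

\begin{proof}
By \eqref{jost} and $|a|=|b|$,
\begin{equation}\label{cauchy}
 D(v)=a+b+O(\eps|b|),\qquad N(v)=it(b-a)+O(\eps|b|).
\end{equation}
So \eqref{norms} follows from Lemmas~\ref{lem:apriori} and~\ref{lem:collar}. For $F=E_\alpha(\cdot,\frac12+it)$, the left hand side in Lemma~\ref{lem:green} equals $2it(b-\Phi a)_\alpha+O(\eps|b|)$. Finally, $\Phi a=U(z,\ell)b$ by Lemma~\ref{lem:collar}.
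\end{proof}

We decompose an eigenfunction $\varphi$ of $\Delta_X$ with eigenvalue $z$ as $\varphi=u+v$ with $u\in\cC$ and $v\perp\cC$. By \eqref{block},
\begin{equation}\label{split}
 (z-A)u=G^*v,\qquad (H-z)v=-Gu .
\end{equation}
The second equation has the form \eqref{eq}. The first one and \eqref{blockest} show that
\begin{equation}\label{near}
 z=\lambda+O(\eps)\qquad\text{whenever }\|v\|\leq\|u\| .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:suff}}

Write $\kappa=\kappa_X$ and $\delta=\delta_X$. Note that $\kappa\leq2$ and $\eps/\kappa\leq\delta$. Let
\[
 J=\bigcup_{i=1}^m\big[\mu_i-c_1\kappa/L,\ \mu_i+c_1\kappa/L\big].
\]
By \eqref{lip} we can fix $c_1>0$ so small that $|z-\lambda|\leq c_0$ and $\kappa(z,\ell)\geq\kappa/2$ on $J$. For $z\in J$, \eqref{match} gives $\kappa|b|\ll\|f\|+\eps|b|$. As $\delta$ is small, the last term can be absorbed. Thus \eqref{norms} yields
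\begin{equation}\label{res}
 \|Kv\|\ll\frac{\|f\|}\kappa,\qquad\|v\|\ll\frac{\sqrt L\,\|f\|}{\kappa}
\end{equation}
for all solutions of \eqref{eq} with $z\in J$. The case $f=0$ shows that $H-z$ is injective, hence invertible.

Let $P$ be the spectral projection of $\Delta_X$ for $J$. If $\varphi=u+v$ is a normalized eigenfunction with eigenvalue in $J$, then $\|v\|\ll\delta$ by \eqref{split} and \eqref{res}. If there were $m+1$ orthonormal such eigenfunctions, their projections to $\cC$ would have the Gram matrix $I+O(\delta^2)$. This is impossible. So $P$ has rank at most $m$, and $\|(1-\Pi)P\|\ll\delta$.

Conversely, let $u_1,\dots,u_m$ be an orthonormal basis of $\cC$ with $Au_i=\mu_iu_i$, and put $v_i=-(H-\mu_i)^{-1}Gu_i$. Then $\|v_i\|\ll\delta$, and
\[
 \|(\Delta_X-\mu_i)(u_i+v_i)\|=\|G^*v_i\|\ll\eps\|Kv_i\|\ll\frac{\eps^2}{\kappa}.
\]
The spectral theorem gives $\|(1-P)(u_i+v_i)\|\ll\eps^2L/\kappa^2=\delta^2$. Hence $\|(1-P)\Pi\|\ll\delta$. Together, the two estimates show that $\|P-\Pi\|\ll\delta$. In particular $P$ has rank $m$. The statement on the eigenvalues follows from \eqref{near}. \qed

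\subsection{The eigenvalue $1/4$}

At $t=0$ the amplitudes are not defined, and we work with the Cauchy data instead.

\begin{prop}\label{prop:quarter}
Let $\lambda=\frac14$. If $\eps L^3$ is sufficiently small, then the spectral projection $P$ of $\Delta_X$ for $\{|z-\frac14|\leq\frac12L^{-3}\}$ satisfies $\|P-\Pi\|\ll\eps L^3$.
\end{prop}

\begin{proof}
By \eqref{blockest}, $\Delta_X$ differs from $\frac14\oplus H$ by an operator of norm $O(\eps)$. We show that $H$ has no eigenvalue $z=\frac14+\zeta$ with $|\zeta|\leq L^{-3}$. The assertion then follows by integrating the two resolvents over the circle $|z-\frac14|=\frac12L^{-3}$.

Assume that $v$ is an eigenfunction of $H$ for such an eigenvalue. By Lemma~\ref{lem:apriori} its Cauchy data $D,N$ do not both vanish, and we normalize $|D|+|N|=1$.

We first use the collars. The substitution $\rho=\ell_j\sinh h$, $\chi=(\rho^2+\ell_j^2)^{1/4}\phi$ turns \eqref{ode} into
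\[
 \chi''=(V-\zeta)\chi,\qquad V(h)=\frac1{4\cosh^2h}.
\]
Let $\chi$ be the even or the odd solution, and put $Q=\chi/\chi'$. Since $V>0$ and $\zeta$ is small, $Q(1)$ is positive and bounded. The equation $Q'=1-(V-\zeta)Q^2$ shows that $0<Q\ll h$ for $1\leq h\leq2L$. Integrating it then gives $Q=h+O(1)$ in this range.

The point $\rho=1$ corresponds to $h=L_j+O(1)$. There $(\chi,\chi')$ agrees with $(\phi,\phi'+\frac12\phi)$ up to a relative error $O(\ell_j^2)$. Hence, on the even and on the odd line of the $j$-th pair, $D$ equals $N$ times a real factor $L_j+O(1)$. These $2k$ lines are orthogonal, so
\begin{equation}\label{fromcollar}
 \langle D,N\rangle\geq\big(\min_jL_j-O(1)\big)|N|^2,\qquad|N|\gg L^{-1}.
\end{equation}

Next we use the core. The matrix $\Phi(\frac12)$ is a real symmetric involution. We mark the components in its two eigenspaces by $\pm$. Let $w$ be a real unit eigenvector, and put $E_w=\sum_\alpha w_\alpha E_\alpha$. For the eigenvalue $+1$, the function $E_w(\cdot,\frac12)$ has the Cauchy data $(2w,0)$. For the eigenvalue $-1$, the function $\partial_sE_w(\cdot,\frac12)$ has the Cauchy data $(\Phi'(\frac12)w,-2w)$. Lemma~\ref{lem:green} therefore gives
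\[
 |N_+|\ll L^{-3},\qquad|D_-|\ll|N|+L^{-3}.
\]
Thus $|\langle D,N\rangle|\ll|N|^2+L^{-3}\ll|N|^2$. For small $\eps$ all $L_j$ are large, and this contradicts \eqref{fromcollar}.
\end{proof}

\subsection{Proof of Theorem A}

On a pinching ray we have $\eps\ll r$ and $L\sim\log(1/r)$. So part (i) follows from Proposition~\ref{prop:quarter}.

Let $t_0>0$. Then $U(\lambda,r\omega)=r^{2it_0}U(\lambda,\omega)$. Therefore
\begin{equation}\label{R}
 \mathcal R=\big\{r>0\ \big|\ r^{-2it_0}\text{ is an eigenvalue of }U(\lambda,\omega)\big\}
\end{equation}
is a union of at most $2k$ geometric progressions of ratio $e^{-\pi/t_0}$, and
\[
 \kappa(\lambda,r\omega)\asymp d(r):=\dist(\log r,\log\mathcal R).
\]
The set of small $r$ with $d(r)<r\log^2r$ has finite measure with respect to $dr/r$. Outside this set \eqref{kappa0} gives $\kappa_X\gg r\log^2r$, and hence $\delta_X\to0$. Theorem~\ref{thm:suff} completes the proof. \qed

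\begin{cor}\label{cor:WP}
Let $\lambda\geq\frac14$, and let $\Omega_r$ be the set of all $(\tau,\ell,\theta)$ with $|\tau|<r$ and $0<\ell_j<r^2$. Outside a subset of $\Omega_r$ whose share of the Weil--Petersson volume tends to $0$ as $r\to0$, the Laplacian $\Delta_X$ has a spectral projection $P$ with $\|P-\Pi\|\ll\sqrt{r\log(1/r)}$.
\end{cor}

\begin{proof}
The volume form is a constant multiple of $d\tau\prod_j\ell_j\,d\ell_j\,d\theta_j$ \cite{WolpertWP}. On $\Omega_r$ we have $\eps\ll r$, and $L\leq3\log(1/r)$ outside a share $O(r^2)$. For $\lambda=\frac14$ we conclude by Proposition~\ref{prop:quarter}.

For $t_0>0$ the phases $\ell_j^{2it_0}$ are independent, and their densities on the circle are bounded uniformly in $r$. The determinant of $I-U(\lambda,\ell)$ is a polynomial in these phases with constant term $1$, so its zero set in the torus is a null set. Its modulus is at most $2^{2k-1}\kappa(\lambda,\ell)$. Hence $\kappa(\lambda,\ell)\geq\sqrt r$ outside a share tending to $0$. Now apply \eqref{kappa0} and Theorem~\ref{thm:suff}.
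\end{proof}

\subsection{Proof of Theorem~\ref{thm:nec}}

Write $u,e,\nu$ for $u_n,e_n,\nu_n$, and note that $\nu=\lambda+O(\eps)$. By hypothesis there are orthonormal eigenfunctions $\varphi_i=\psi_i+v_i$, $i=1,\dots,m$, with $\psi_i\in\cC$, $v_i\perp\cC$ and $\|v_i\|\to0$. Their eigenvalues are $z_i=\lambda+O(\eps)$ by \eqref{near}. Let $b_i$ be the amplitude vector $b$ of $v_i$. Since the sequence is balanced, \eqref{norms} gives
\begin{equation}\label{bsmall}
 b_i=o(L^{-1/2}).
\end{equation}

We apply \eqref{match} with $f=-G\psi_i$. By \eqref{taylor} and the orthogonality of cusp forms and Eisenstein series,
\[
 (I-U(z_i,\ell))b_i=-\frac1{2it_0}W_p\psi_i+o(\eps).
\]
The Gram matrix of the $\psi_i$ tends to $I$. So $u=\sum_i\gamma_i\psi_i$ with bounded $\gamma_i$, and
\begin{equation}\label{sum}
 \sum_i\gamma_i(I-U(z_i,\ell))b_i=-\frac1{2it_0}W_pu+o(\eps).
\end{equation}
Since $|W_pu|\gg\eps$, we infer from \eqref{bsmall} that $\eps=o(L^{-1/2})$. Then \eqref{norms} gives $\|Kv_i\|=o(L^{-1/2})$. By the first equation in \eqref{split},
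\[
 \sum_i\gamma_i(z_i-\nu)\psi_i=(A-\nu)u+\sum_i\gamma_iG^*v_i=o(\eps L^{-1/2}).
\]
Hence $\gamma_i(z_i-\nu)=o(\eps L^{-1/2})$ for each $i$. By \eqref{lip} and \eqref{bsmall}, we may therefore replace each $z_i$ in \eqref{sum} by $\nu$ at the cost of an error $o(\eps)$. Taking the inner product with $e$ we obtain
\[
 \eps\ll\Big|\sum_i\gamma_ib_i\Big|\,\big|(I-U(\nu,\ell)^*)e\big|=o(L^{-1/2})\,\big|(I-U(\nu,\ell))e\big| .
\]
This is the claim. \qed

\begin{cor}\label{cor:crit}
Let $\lambda>\frac14$, and let $X_n\to Y$ be a balanced sequence.
\begin{enumerate}[{\rm (i)}]
\item If $\|W_p\|\gg\eps$ and $\cC$ is attained, then $\eps^2L\to0$.
\item If $\eps^2L\to0$, then $\cC$ is attained after the length vectors $\ell$ are multiplied by suitable factors $\sigma_n\in[e^{-\pi/t_0},1]$.
\item Let $u$ and $e$ be unit eigenvectors of $A$ and of $U(\mu_i,\ell)$ for a pair of eigenvalues that realizes the minimum $\kappa_X$. If $|\langle W_pu,e\rangle|\gg\eps$, then $\cC$ is attained if and only if $\delta_X\to0$.
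\end{enumerate}
\end{cor}

\begin{proof}
For (i), some vector $u$ of an orthonormal eigenbasis of $A$ has $|W_pu|\gg\eps$. Apply Theorem~\ref{thm:nec} with $e=W_pu/|W_pu|$. Part (iii) is the combination of Theorems~\ref{thm:suff} and~\ref{thm:nec}.

For (ii), passing from $\ell$ to $\sigma\ell$ changes each $\mu_i$ by $O(|\ell|^2)$. On a balanced sequence $|\ell|^2L\to0$. By \eqref{lip}, the matrix $U(\mu_i,\ell)$ is thus replaced by $\sigma^{2it_0}U(\mu_i,\ell)+o(1)$. These $m$ matrices have at most $2km$ eigenvalues in total, and $\sigma^{2it_0}$ runs through the whole unit circle. So we can achieve $\kappa_X\gg1$, and Theorem~\ref{thm:suff} applies.
\end{proof}

\subsection{Proof of Theorem B}

Let $\xi$ be the direction of the ray, and suppose that $W_\xi\neq0$. Choose a unit eigenvector $e$ of $U(\lambda,\omega)$ that is not orthogonal to the range of $W_\xi$. Let $r_n^0\to0$ be the progression in \eqref{R} on which $U(\lambda,r_n^0\omega)e=e$. In an orthonormal eigenbasis of $A$ at the parameter $r_n^0$ we find a vector $u_n$ with $|\langle W_\xi u_n,e\rangle|\gg1$. Let $\nu_n=\frac14+t_n^2$ be its eigenvalue, and put
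\[
 r_n=(r_n^0)^{t_0/t_n}.
\]
Since $t_n=t_0+O(\eps)$, we have $r_n=r_n^0(1+O(\eps L))$. Between $r_n^0$ and $r_n$ the parameter $p$, and hence $A$, therefore changes by $O(\eps^2L)$. At the parameter $r_n$ we get
\[
 \|Au_n-\nu_nu_n\|\ll\eps^2L=o(\eps L^{-1/2}),\qquad|\langle W_pu_n,e\rangle|\gg\eps,
\]
and
\[
 U(\nu_n,r_n\omega)e=(r_n^0)^{2it_0}U(\nu_n,\omega)e=e+O(\eps).
\]
If $\cC$ were attained along a subsequence, Theorem~\ref{thm:nec} would give $\eps\sqrt L=o(\eps)$, which is absurd. This proves the first part.

Now let all curves of a pants decomposition have length $r$. Then $Y$ consists of $2g-2$ copies of the thrice-punctured sphere $Y_1=\Gamma(2)\backslash\h$, and $\xi=(1,\dots,1)$. Let $\dot g$ be the derivative of $g_p$ at $0$ in the direction $\xi$, restricted to one copy. The following description is the infinitesimal form of an expansion by Obitsu and Wolpert \cite{OW}. In our case it has a short direct proof.

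\begin{lemma}\label{lem:gdot}
We have $\dot g=\psi g_0+\mathcal L_Zg_0$, where $\psi=\frac13\sum_\alpha E_\alpha(\cdot,2)$, the sum runs over the three cusps of $Y_1$, and the vector field $Z$ and its derivatives grow at most polynomially in $y$.
\end{lemma}

\begin{proof}
In the ends, \eqref{collar} gives $\dot g=dx^2-dy^2$. Let $Z_1$ be a vector field that equals $-\frac13y^3\partial_y$ there. Then, in the ends,
\[
 \mathcal L_{Z_1}g_0=\tfrac23y^2g_0-2\,dy^2,\qquad\dot g-\mathcal L_{Z_1}g_0=\tfrac13y^2g_0 .
\]
So the trace-free part of $\dot g-\mathcal L_{Z_1}g_0$ has compact support. To write it as the trace-free part of $\mathcal L_{Z_2}g_0$ is a $\bar\partial$-equation for $Z_2$ on the Riemann sphere. Since $H^1(P^1\C,\mathcal O(-1))=0$, it has a solution that vanishes at the three punctures. This solution is holomorphic near the punctures. In the coordinates $(x,y)$ it is thus a constant field up to $O(e^{-2\pi y})$, and $\mathcal L_{Z_2}g_0=O(y^{-1})g_0$.

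With $Z=Z_1+Z_2$ we obtain $\dot g=\psi g_0+\mathcal L_Zg_0$, where $\psi=\frac13y^2+O(y^{-1})$ in each end. All $g_p$ have curvature $-1$, and therefore $(\Delta_Y+2)\psi=0$. The difference $\psi-\frac13\sum_\alpha E_\alpha(\cdot,2)$ solves the same equation and tends to $0$ in the cusps. It vanishes by the maximum principle.
\end{proof}

Let $\lambda=\frac14+t_0^2$ be the eigenvalue of an even Maass cusp form for $\PSL_2(\Z)$, so that $t_0>0$. In the standard coordinates of $\h$ there is an even Hecke eigenform
\[
 u=\sum_{n\geq1}a_n\sqrt y\,K_{it_0}(2\pi ny)\cos(2\pi nx),\qquad a_1=1,
\]
with this eigenvalue. We regard $u$ as an element of $\cC$ supported on one copy of $Y_1$. By Lemma~\ref{lem:gdot},
\[
 \dot\Delta_\xi u=-\lambda\psi u+(\lambda-\Delta_Y)Zu .
\]
The function $Zu$ decays exponentially, so the second term does not contribute to \eqref{W}. On $Y_1$ we have $\sum_\alpha E_\alpha(\cdot,s)=2^{-s}E(\cdot,s)$, where $E$ is the Eisenstein series for $\PSL_2(\Z)$. The sum of the components of $W_\xi u$ is therefore a nonzero multiple of
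\[
 \int_{\PSL_2(\Z)\backslash\h}u\,E(\cdot,2)\,E(\cdot,\tfrac12+it_0)=\int_0^\infty\!\!\int_0^1u\,E(\cdot,\tfrac12+it_0)\,dx\,dy .
\]
The nonconstant part of $E(\cdot,\frac12+it_0)$ is a nonzero multiple of the series for $u$ with $a_n$ replaced by $\eta_n=\sum_{cd=n}(c/d)^{it_0}$. Hence the last integral is a nonzero multiple of
\[
 \int_0^\infty yK_{it_0}(2\pi y)^2\,dy\cdot\sum_{n\geq1}\frac{a_n\eta_n}{n^2}.
\]
The first factor is positive. By the Hecke relations the second one equals
\[
 \frac{L(2+it_0,u)\,L(2-it_0,u)}{\zeta(4)},\qquad L(s,u)=\sum_{n\geq1}a_nn^{-s}.
\]
The bound $a_n\ll n^{1/2}$ justifies the interchange of sum and integral. It also shows that the Euler product of $L(s,u)$ converges absolutely on $\Rea s=2$. Thus $W_\xi u\neq0$, and Theorem~B is proved. \qed

\subsection{Limits of Eisenstein type}

We call a function $F\neq0$ on $Y$ a \emph{limit function} for $\lambda$ if it is the locally uniform limit of eigenfunctions, normalized in any way, of closed surfaces $X_n\to Y$ with eigenvalues tending to $\lambda$.

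\begin{thm}\label{thm:eis}
Suppose that $\lambda=\frac14+t_0^2>\frac14$ is not an eigenvalue of $\Delta_Y$. For $a\in\C^{2k}$ put $E_a=\sum_\alpha a_\alpha E_\alpha(\cdot,\frac12+it_0)$.
\begin{enumerate}[{\rm (i)}]
\item Every limit function for $\lambda$ has the form $E_a$, where $\Phi(\frac12+it_0)a$ lies in $\ker(I-U(\lambda,\omega))$ for some $\omega\in(0,\infty)^k$.
\item If this kernel is one-dimensional, then the corresponding nonzero functions $E_a$ are limit functions.
\end{enumerate}
\end{thm}

\begin{proof}
Here $\cC=0$, so the eigenfunctions $\varphi_n$ solve \eqref{eq} with $f=0$.

(i) Let $\varphi_n\to F$, with eigenvalues $\frac14+t_n^2$. The Cauchy data converge by elliptic regularity. By \eqref{cauchy} the amplitudes converge too, say to $a$ and $b$. Along a subsequence each phase $\ell_j^{2it_n}$ converges, and we write the limit as $\omega_j^{2it_0}$. Lemma~\ref{lem:collar} and \eqref{match} give $\Phi a=U(\lambda,\omega)b=b$. Hence the eigenfunction $F-E_a$ has no constant terms. It is square-integrable by \eqref{norms} and Fatou's lemma, so it vanishes.

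(ii) Take $\tau=0$ and $\ell=e^{-\pi n/t_0}\omega$, so that $U(\lambda,\ell)=U(\lambda,\omega)$. Let $b=\Phi a$ span the kernel. By Lemma~\ref{lem:collar}, equation \eqref{ode} has solutions on the collars with the amplitudes $(a,b)$. On $\frac12\leq|\rho|\leq1$ they differ from the constant terms of $E_a$ by $O(\eps)$ in $C^2$. We substitute them for these constant terms, using a fixed cutoff function on this interval. The result is a smooth function $\widetilde E$ on $X$ with $\|\widetilde E\|\gg1$ and $\|(\Delta_X-\lambda)\widetilde E\|\ll\eps$.

So $\Delta_X$ has an eigenvalue $z_n=\lambda+O(\eps)$, and $U(z_n,\ell)\to U(\lambda,\omega)$ by \eqref{lip}. By \eqref{norms} we can normalize an associated eigenfunction so that its amplitude vector has norm $1$. These eigenfunctions are bounded in $L^2_{\rm loc}(Y)$, so a subsequence converges smoothly on compact sets. By the proof of (i), the limit is a nonzero multiple of $E_a$.
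\end{proof}

\begin{proof}[Proof of Theorem C]
For $k=1$ we have $U(\lambda,\omega)=\omega^{2it_0}U(\lambda,1)$. The nonzero kernels in Theorem~\ref{thm:eis} are thus the eigenspaces of the unitary $2\times2$ matrix $U(\lambda,1)$. The eigenvalues of $\Delta_Y$ form a discrete set. It remains to show that $U(\lambda,1)$ is scalar only for a discrete set of $\lambda$.

Otherwise it is scalar for all $s$, by analytic continuation. Then $\Phi(s)$ multiplies $(1,\pm1)$ by $\phi_\pm=\Phi_{11}\pm\Phi_{12}$, and
\[
 \phi_+(s)=\frac{c_{\rm odd}}{c_{\rm ev}}\,\phi_-(s)=\tan^2\Big(\frac{\pi s}2\Big)\phi_-(s).
\]
So the Dirichlet series in $\phi_+$ vanishes at all positive even integers, and hence identically. This contradicts the unitarity of $\Phi$ on the line $\Rea s=\frac12$.
\end{proof}

\section{A few remarks}\label{sec:remarks}

\begin{enumerate}[(a)]
\item For a multiple eigenvalue, Theorem~A provides an orthonormal basis of limits, and this basis may depend on the sequence. We do not claim that every single vector of a multiple eigenspace is a limit of eigenfunctions.

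\item Theorems~A and~C and the example in Theorem~B are unconditional. The necessary conditions in Corollary~\ref{cor:crit} assume that certain Phillips--Sarnak integrals do not vanish. If they vanish, terms of higher order in $p$ have to be taken into account, and we have not determined the exact exceptional set in that case.

\item Let $\lambda>\frac14$ be simple, and let $W_\xi\neq0$. By Theorem~B, no branch of eigenfunctions defined along the whole ray converges to the cusp form in $L^2$. By Theorem~A, the cusp form is nevertheless close to an eigenfunction for most parameters. The approximating eigenfunctions thus cannot be found by following a single analytic branch of the kind studied in \cite{Wolpert,Judge2}.
\end{enumerate}

\appendix

\section{The family of metrics}

\begin{proof}[Proof of Lemma~\ref{lem:family}]
Let $h$ denote the distance from a boundary geodesic of length $l$. Near this geodesic the metric is $dh^2+l^2\cosh^2h\,dx^2$, which takes the form \eqref{collar} in the coordinate $\rho=l\sinh h$. By the collar theorem \cite[Chapter~4]{Buser}, these coordinates describe disjoint embedded annuli for $\rho<l/\sinh(l/2)$. For small $l$ this includes $\rho\leq\frac32$.

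Remove the sets $\{\rho<1\}$ from $Y_{\tau,\ell}$. What remains is glued from truncated right-angled hexagons, two for each pair of pants. A side on a curve $\{\rho=1\}$ has length $\frac12(1+l^2)^{1/2}$ and constant geodesic curvature $(1+l^2)^{-1/2}$. In a pair of pants with boundary lengths $l,l',l''$, the seam between the first two boundary curves has length $d$ with
\[
 e^d=\frac{R+\sqrt{R^2-T^2}}{T},\qquad R=\cosh\tfrac l2\cosh\tfrac{l'}2+\cosh\tfrac{l''}2,\qquad T=\sinh\tfrac l2\sinh\tfrac{l'}2 .
\]
Truncation at the first curve multiplies $e^d$ by $l/(1+\sqrt{1+l^2})$, and likewise for the second. Since $l/\sinh(l/2)$ is analytic in $l^2$, all side lengths and curvatures are smooth functions of $p$. At $p=0$ they are those of the core of $Y$.

The truncated surfaces therefore form a smooth family of compact hyperbolic surfaces with boundary. We trivialize this family smoothly, by maps that preserve the coordinates $(\rho,x)$ near the boundary and equal the identity at $p=0$. Here $x$ is measured from a seam. Extending by \eqref{collar} gives metrics $g_p$ on $Y$.

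Their area forms equal $d\rho\,dx$ on a neighborhood of the ends. By the Gauss--Bonnet theorem, the area of each component does not depend on $p$. Moser's argument \cite{Moser} then gives diffeomorphisms, smooth in $p$ and supported in the interior of the core, that make the area form independent of $p$.
\end{proof}

\end{document}
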